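# The similarity constant of a polynomially bounded matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** The largest similarity constant of an $n\times n$ matrix with a fixed polynomial bound $c>1$ was known to lie between the orders $\sqrt{\log n}$ (Pisier) and $\log n$ (Bourgain). We show that neither bound is sharp. The answer is $\log n\cdot e^{-\Theta(\log^*n)}$, where $\log^*$ is the iterated logarithm. We also improve Peller's logarithmic estimate for polynomials of power bounded operators.

## 1. Introduction

An operator $T$ on a Hilbert space has *polynomial bound $c$* if $\|p(T)\|\le c\|p\|_\infty$ for all scalar polynomials $p$, the supremum being taken on the unit circle. Put
$$\operatorname{Sim}(T)=\inf\{\|S\|\|S^{-1}\|:\ \|S^{-1}TS\|\le1\}.$$
Let $\sigma(n,c)$ be the supremum of $\operatorname{Sim}(T)$ over $n\times n$ matrices with polynomial bound $c$. Determining its growth is the quantitative form of Halmos's similarity problem.

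Throughout, $C,\gamma$ denote positive absolute constants that may change from line to line. The best bounds known to me are
$$\gamma(c-1)\sqrt{\log n}\le\sigma(n,c)\le Cc^4\log n .$$
The upper bound is due to Bourgain [B2]. The lower bound is from Pisier's solution of Halmos's problem [Pi, §4], which leaves the sharpness of Bourgain's estimate open.

Let $\log^*x$ be the number of applications of $\log_2$ needed to bring $x$ down to a value at most $1$.

**Theorem 1.** For all $c>1$ and $n\ge2$,
$$\gamma\Big(\frac{c-1}{c+15}\Big)^{2\log^*n}\log n\ \le\ \sigma(n,c)\ \le\ Cc^4\,e^{-\gamma c^{-4}\log^*n}\,\log n .$$

Thus, for every fixed $c>1$, the ratio $\log n/\sigma(n,c)$ tends to infinity, but more slowly than every fixed iterate of the logarithm. The exact coefficient of $\log^*n$ in the exponent is not determined here.

The upper bound rests on the following result. For a polynomial $P$ with matrix coefficients, write $P(T)=\sum_k\hat P(k)\otimes T^k$.

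**Theorem 2.** Suppose $\sup_{k\ge0}\|T^k\|\le c$. Every matrix polynomial $P$ of degree at most $N$, where $N\ge2$, satisfies
$$\|P(T)\|\le Cc^2\,e^{-\gamma c^{-4}\log^*N}\,\log N\,\|P\|_\infty .$$

This improves Peller's bound $Cc^2\log N$ [Pe], even for scalar polynomials. That logarithm is described as best possible in the survey [BB], but Theorem 2 shows that it is not attained for any fixed $c$. For matrix polynomials, the examples of Section 2 show that the form of Theorem 2 is optimal.

**Method.** Mei [M] estimates operator-valued paraproducts using the martingale product rule and the maximal function of *norms*. He then shows, using the Hilbert matrix, that a dimensional loss appears when one asks instead for a common majorant in the *operator order*.

We turn this discrepancy into a construction. We build adapted matrices $B_\ell$ such that $\mathbb E\max_\ell\|B_\ell x\|^2\le C\|x\|^2$ for each vector $x$, while the matrices $B_\ell^*B_\ell$ have normalized trace $1$ and almost orthogonal ranges. Through the product rule, the first property controls scalar polynomials. The second produces a matrix polynomial that is large at $T$. The derivation built on an analytic martingale follows Pisier [Pi]. The upper bound combines a paraproduct estimate with the boundedness of the Hilbert matrix.

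Besides Doob's inequality, we use four published results.

- **Paulsen [Pa].** $\operatorname{Sim}(T)=\sup\|P(T)\|$, over matrix polynomials with $\|P\|_\infty\le1$.
- **Bourgain [B1].** A bounded linear map $v$ from the disc algebra to a Hilbert space satisfies $\sum\|v(a_j)\|^2\le C\|v\|^2\|\sum|a_j|^2\|_\infty$.
- **Nehari–Page [Pg].** The $L^\infty$ distance of a matrix function $\Phi$ from $H^\infty$ is the norm of $f\mapsto\mathbb P_-(\Phi f)$ on vector-valued $H^2$. Here $\mathbb P_-$ projects onto negative frequencies.
- **Lévy (see [L]).** A real $L$-Lipschitz function $\varphi$ on the unit sphere of $\mathbb C^D$ satisfies $\Pr(|\varphi-\mathbb E\varphi|>t)\le2e^{-\gamma Dt^2/L^2}$.

Notation is local to each section.

## 2. The lower bound

### 2.1 A family of matrices

Fix a large absolute integer $M_*$. Starting from any integer at least $M_*$, iterate $x\mapsto\lceil\log_2x\rceil$ until the value falls below $M_*$. List the values as
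$$M_r>\dots>M_1\ge M_*>M_0 .$$
Put $\mu_s=M_1\cdots M_s$, $\mu_0=1$ and $\mu=\mu_r$. If $M_*$ is large enough, then
$$r\le\log^*M_r,\qquad\sum_{s\ge1}M_s^{-1}\le\tfrac12,\qquad3\mu_{s-1}^{27}\le M_s\quad(s\ge1).\tag{1}$$

Let $E_s$ be a Hilbert space of dimension $2M_r^{13}\mu_s^4$, and let $\tau$ denote normalized trace. Fix a self-adjoint unitary $J$ on $E_0$ with $\tau(J)=0$. The *labels* at stage $s\ge1$ are the elements of
$$\Lambda_s=\{1,\dots,M_s\}\times\{1,\dots,M_s^{26}\}.$$

We shall choose maps $b_\alpha:E_s\to E_{s-1}$, for $\alpha\in\Lambda_s$, with $b_\alpha b_\alpha^*=M_s^4I$. Set
$$\mathcal X_0=\{I,J\},\qquad\mathcal X_s=\{I\}\cup\{b_\alpha^*Xb_\alpha:\ X\in\mathcal X_{s-1},\ \alpha\in\Lambda_s\}.$$
Then $\tau(b_\alpha^*Xb_\alpha)=\tau(X)$. By (1), $\mathcal X_{s-1}$ has at most $M_s$ elements, each self-adjoint and of norm at most $M_s$.

**Lemma 3.** The maps can be chosen so that, for each $s\ge1$ and with $M=M_s$:

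(i) $\|\sum_{\alpha\in S}b_\alpha^*b_\alpha\|\le M^4(1+C/M)$ whenever $S\subset\Lambda_s$ and $|S|\le M$.

(ii) For each $x\in E_s$, all but at most $M^{13}$ labels $\alpha\in\Lambda_s$ satisfy
$$\big|\langle Xb_\alpha x,b_\alpha x\rangle-\tau(X)\|x\|^2\big|\le\|x\|^2/M\quad\text{for all }X\in\mathcal X_{s-1}.$$

*Proof.* Proceed by induction on $s$. Let $D'=\dim E_{s-1}\ge M^{13}$ and $D=M^4D'$. Take $b_\alpha=M^2\Pi U_\alpha$, where $\Pi:E_s\to E_{s-1}$ is a fixed coisometry and the $U_\alpha$ are independent Haar unitaries.

For $\alpha\ne\beta$ and unit vectors $x,y\in E_{s-1}$, Lévy's inequality gives
$$\Pr\big(\operatorname{Re}\langle b_\alpha b_\beta^*x,y\rangle>CM^2\big)\le2e^{-10D'}.$$
Take a union bound over $\alpha,\beta$ and over $x,y$ in a $\frac14$-net of size at most $9^{2D'}$. With probability greater than $\frac12$, we get $\|b_\alpha b_\beta^*\|\le2CM^2$ for all $\alpha\ne\beta$. The norm in (i) equals that of the block matrix $(b_\alpha b_\beta^*)_{\alpha,\beta\in S}$, so (i) follows.

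For a fixed unit vector $x$, call $\alpha$ bad if the deviation in (ii) exceeds $1/(2M)$ for some $X$. The quadratic forms involved are $2M^5$-Lipschitz on the sphere. Hence labels are bad independently, each with probability at most $2Me^{-\gamma D/M^{12}}$.

Take a net of mesh $1/(4M^6)$ and size at most $(12M^6)^{2D}$. The probability that one of its points has at least $M^{13}$ bad labels is at most
$$(12M^6)^{2D}\big(2M^{28}e^{-\gamma D/M^{12}}\big)^{M^{13}}<\tfrac12 .$$
Passing to a nearest net point changes each form by at most $1/(2M)$. This gives (ii). ∎

### 2.2 An analytic martingale and a tree of times

Let $\theta_0$ be uniform on $[0,2\pi]$ and let $\theta_k=\theta_{k-1}+2^{-k}Y_k$, with independent standard Cauchy variables $Y_k$. Let $\mathcal F_k$ be generated by $\theta_0,\dots,\theta_k$ and by one independent auxiliary uniform variable for each time up to $k$. Put
$$\zeta_k=e^{i\theta_k},\qquad Z_k=e^{-2^{-k}}\zeta_k,\qquad f_k=f(Z_k),\qquad\partial_kp=2^{-k}Z_kp'(Z_k).$$

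For a polynomial $p$, the sequence $(p_k)$ is a martingale, and
$$|\partial_kp|^2\le\mathbb E\big(|p_{k+1}-p_k|^2\mid\mathcal F_k\big).\tag{2}$$
Indeed, $h(x)=p(\exp(i\theta_k+2^{-k-1}(ix-1)))$ is bounded and analytic in the upper half-plane. It satisfies $h(Y_{k+1})=p_{k+1}$, $h(i)=p_k$ and $2|h'(i)|=|\partial_kp|$. The Cauchy law is harmonic measure at $i$. Both claims follow by composing with $w\mapsto i(1+w)/(1-w)$ and using the mean value property and Parseval's identity.

We need the scalar paraproduct estimate. If $[a_i,a_i']$ are successive nonoverlapping time intervals and $y_i\ge0$ is $\mathcal F_{a_i'}$-measurable, then
$$\mathbb E\sum_i|p_{a_i'}-p_{a_i}|^2y_i\le5\|p\|_\infty^2\,\mathbb E\max_iy_i.\tag{3}$$
To see this, replace $y_i$ by its running maximum, sum by parts, and use $\mathbb E(\sum_{j\ge i}|p_{a_j'}-p_{a_j}|^2\mid\mathcal F_{a_i'})\le5\|p\|_\infty^2$.

Put $L_s=30M_{s-1}$, so that $2^{L_s}\ge M_s^{30}$. Define $m_0=0$ and $m_s=M_s(L_s+m_{s-1})$. Then
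$$m_r=\mu\sum_{s=1}^rL_s/\mu_{s-1}\le C\mu.\tag{4}$$

Form a tree whose root has level $r$ and times $t=0$, $t^+=m_r$. A node $u$ of level $s\ge1$ has $M_s$ children, of level $s-1$. Its $i$th child $v$ has times
$$t_v^-=t_u+(i-1)(L_s+m_{s-1}),\qquad t_v=t_v^-+L_s,\qquad t_v^+=t_v+m_{s-1}.$$
The intervals $[t_v^-,t_v^+]$ of the children tile $[t_u,t_u^+]$. There are $\mu$ leaves, and the times $t_v$ are distinct.

Divide the circle into $M_s^{26}$ equal arcs $I_q$. Let $\phi_{s,q}$ be the Fejér mean of order $M_s^{28}$ of $1_{I_q}$. These functions form a nonnegative partition of unity, and each has integral $M_s^{-26}$. Moreover,
$$\sum_q\|\phi_{s,q}\|_2^2\ge2\sum_q\int_{I_q}\phi_{s,q}-1\ge1-1/M_s,\tag{5}$$
because the Fejér kernel of order $N$ has first absolute moment $O(\log N/N)$.

For $u,v$ as above, use the auxiliary variable at time $t_v$ to select $q_v=q$ with probability $\phi_{s,q}(\zeta_{t_v}^{2^{t_v^-}})$. Set
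$$\alpha_v=(i,q_v),\qquad B_{\rm root}=I,\qquad B_v=b_{\alpha_v}B_u .$$
Thus $B_v$ is $\mathcal F_{t_v}$-measurable.

The variable $2^{t_v^-}(\theta_{t_v}-\theta_{t_v^-})$ is Cauchy of scale at least $\frac12$. Modulo $2\pi$, its density is at most five times the uniform density. Consequently
$$\Pr(q_v=q\mid\mathcal F_{t_v^-})\le5M_s^{-26}.\tag{6}$$

### 2.3 Two estimates

Let $f$ be an $E_r$-valued polynomial in $z$ or in $\bar z$. Write $f_v^\pm=f_{t_v^\pm}$, with the convention $f^-_{\rm root}=0$. Define
$$N_s(f)^2=\sum_{v\text{ of level }s}\mathbb E\|B_v(f_v^+-f_v^-)\|^2,\qquad N(f)=\sum_{s=0}^rN_s(f).$$
Let $f^*$ be the maximum of all the numbers $\|B_vf_v^-\|$ and $\|B_vf_k\|$, where $v$ is any node and $t_v\le k\le t_v^+$.

**Lemma 4.** We have $\|f^*\|_2\le6N(f)$. For $f$ analytic and $p$ a scalar polynomial,
$$N_s(pf)\le\|p\|_\infty\Big(N_s(f)+8\sum_{j>s}N_j(f)\Big).\tag{7}$$
The same holds for antianalytic $f$, with $\bar p$ in place of $p$.

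*Proof.* Let $u$ have level $j\ge1$ and write $M=M_j$. For a child $v$ of $u$, put
$$x_v=B_u(f_v^--f_u^-),\qquad G_v=\max_w\|B_w(f_v^--f_u^-)\|,$$
where $w$ runs over $v$ and its descendants.

Each squared norm in this maximum equals $\langle Xb_{\alpha_v}x_v,b_{\alpha_v}x_v\rangle$ for some $X\in\mathcal X_{j-1}$ with $\tau(X)=1$. So always $G_v^2\le M^5\|x_v\|^2$. Since $x_v$ is $\mathcal F_{t_v^-}$-measurable, Lemma 3(ii) and (6) give $G_v^2\le2\|x_v\|^2$ outside an event of conditional probability at most $5M^{-13}$. Hence
$$\mathbb E(G_v^2-2\|x_v\|^2)_+\le M^{-1}\mathbb E\|x_v\|^2.$$
Apply Doob's inequality to the martingale $B_u(f_k-f_u^-)$, $t_u\le k\le t_u^+$. Maximizing over the $M$ children of $u$, we obtain
$$\mathbb E\max_vG_v^2\le3\,\mathbb E\max_v\|x_v\|^2\le12\,\mathbb E\|B_u(f_u^+-f_u^-)\|^2.$$

Thus $G^{(j)}=\max\{G_v:v\text{ of level }j-1\}$ has $L^2$ norm at most $\sqrt{12}N_j(f)$. Telescoping along the path to a node $w$ of level $s$ gives
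$$\|B_wf_w^-\|\le\sum_{j>s}G^{(j)}.\tag{8}$$
Another use of Doob's inequality yields $\|f^*\|_2\le(\sqrt{12}+2)N(f)$.

For $s=r$, (7) is immediate. For $s<r$, use the product rule
$$(pf)_v^+-(pf)_v^-=p_v^+(f_v^+-f_v^-)+(p_v^+-p_v^-)f_v^-.$$
Estimate the second term by (3) and (8), noting that $\sqrt{60}<8$. ∎

Choose arbitrary signs $\varepsilon_{\ell,\mathbf q}$, one for each leaf $\ell$ and each possible list $\mathbf q$ of the choices $q_v$ on the path to $\ell$. Let $\varepsilon_\ell$ be the sign belonging to the list actually selected. For $f$ analytic and $g$ antianalytic, define
$$\Gamma_p(f,g)=\sum_\ell\mathbb E\Big[\varepsilon_\ell\,\bar\zeta_k^{\,2^k}\,\partial_kp\ \langle JB_\ell f_k,B_\ell g_k\rangle\Big],\qquad k=t_\ell .$$

**Lemma 5.** $|\Gamma_p(f,g)|\le C\|p\|_\infty N(f)N(g)$.

*Proof.* Assume $\|p\|_\infty=1$. Write $[x,y]=\langle JB_\ell x,B_\ell y\rangle$. Then
$$[f_k,g_k]=[f_k-f_\ell^-,g_k]+[f_\ell^-,g_k-g_\ell^-]+\sum_{(u,v)}\Big([f_v^--f_u^-,g_v^-]+[f_u^-,g_v^--g_u^-]\Big),$$
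where $(u,v)$ runs over the parent–child pairs on the path to $\ell$. By Cauchy–Schwarz, (2) and (3), the first two terms contribute at most
$$\sqrt5\big(N_0(f)\|g^*\|_2+N_0(g)\|f^*\|_2\big).$$

Now fix the level $s$ of $u$ and write $M=M_s$. The vectors $x_v=B_u(f_v^--f_u^-)$ and $y_v=B_ug_v^-$ are $\mathcal F_{t_v^-}$-measurable. We have
$$|[f_v^--f_u^-,g_v^-]|\le\rho_v\|x_v\|\|y_v\|,\qquad\rho_v=\max_{X\in\mathcal X_{s-1},\,\tau(X)=0}\frac{|\langle Xb_{\alpha_v}x_v,b_{\alpha_v}y_v\rangle|}{\|x_v\|\|y_v\|},$$
with $0/0=0$. Always $\rho_v\le M^5$. By Lemma 3(ii) and polarization, $\rho_v\le2/M$ for all but $4M^{13}$ labels. So (6) gives
$$\mathbb E(\rho_v^2\mid\mathcal F_{t_v^-})\le4M^{-2}+20M^{-3}\le5M^{-2}.$$

There are $\mu_s\le M^2$ leaves below $u$, and $\mathbb E\|x_v\|^2\le\mathbb E\|B_u(f_u^+-f_u^-)\|^2$. Summing over all leaves, with $v$ the ancestor of $\ell$ at level $s-1$, we get
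$$\sum_\ell\mathbb E\,\rho_v^2\|x_v\|^2\le5N_s(f)^2.$$
Also $\sum_\ell\mathbb E|\partial_kp|^2\|y_v\|^2\le5\|g^*\|_2^2$, by (2) and (3). These terms therefore contribute at most $5N_s(f)\|g^*\|_2$.

In the same way, the terms $[f_u^-,g_v^--g_u^-]$ contribute at most $5N_s(g)\|f^*\|_2$. Sum over $s$ and use Lemma 4. ∎

### 2.4 The operator

Put $\kappa=(c-1)/(c+15)$, so that $8\kappa/(1-\kappa)=(c-1)/2$. Let $H$ and $H'$ be the completions of the analytic and antianalytic $E_r$-valued polynomials in the Hilbert norm
$$\|f\|^2=\sum_{s=0}^r\kappa^{2(r-s)}N_s(f)^2.$$
The constants embed isometrically in both spaces.

By (7) and Young's inequality, the multiplication operators $\mathsf M_p$ on $H$ and $\mathsf M_{\bar p}$ on $H'$ have norm at most $\frac{c+1}2\|p\|_\infty$.

We also have $N(f)\le\kappa^{-r}(1-\kappa)^{-1/2}\|f\|$. So the form in Lemma 5 defines an operator $\Gamma_p:H\to H'$ with
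$$\lambda\|\Gamma_p\|\le\tfrac{c-1}2\|p\|_\infty,\qquad\text{where }\lambda=\gamma\kappa^{2r+1}.$$
The Leibniz rule gives $\Gamma_{pq}=\Gamma_p\mathsf M_q+\mathsf M_{\bar p}^*\Gamma_q$. Hence there is an operator $T$ on $H'\oplus H$ such that
$$p(T)=\begin{pmatrix}\mathsf M_{\bar p}^*&\lambda\Gamma_p\\0&\mathsf M_p\end{pmatrix}.$$
It has polynomial bound $c$ for every choice of signs.

### 2.5 The matrix polynomial

Fix a leaf $\ell$ and put $k=t_\ell$. For $1\le s\le r$, let $a_s$ be the time $t^-$ of the node of level $s-1$ on its path. Then $a_{s-1}\ge a_s+L_s$ for $s\ge2$, and $k=a_1+L_1$.

For $\mathbf q=(q_1,\dots,q_r)$, let $A_{\ell,\mathbf q}$ be the value of $B_\ell^*JB_\ell$ for those choices, and put
$$\Phi_{\ell,\mathbf q}(z)=z^{2^k}\prod_{s=1}^r\phi_{s,q_s}(z^{2^{a_s}}).$$
Since $\sum_sM_s^{28}2^{-L_s}\le\frac12$, its frequencies lie in $[\frac122^k,\frac322^k]$. With the bar denoting entrywise conjugation, define
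$$P=\mu^{-4}\sum_{\ell,\mathbf q}\varepsilon_{\ell,\mathbf q}\,\Phi_{\ell,\mathbf q}\,\overline{A_{\ell,\mathbf q}} .$$

**The norm of $P$.** Fix $z$ on the circle. Select all the $q_v$ independently, now with probabilities $\phi_{s,q}(z^{2^{t_v^-}})$. Then $\overline{P(z)}$ is an average of matrices $\mu^{-4}\sum_\ell c_\ell B_\ell^*JB_\ell$ with $|c_\ell|=1$. Siblings have distinct labels, so Lemma 3(i) gives
$$\Big\|\sum_\ell c_\ell B_\ell^*JB_\ell\Big\|\le\Big\|\sum_\ell B_\ell^*B_\ell\Big\|\le\prod_sM_s^4(1+C/M_s)\le C\mu^4.$$
Thus $\|P\|_\infty\le C$.

**The norm of $P(T)$.** Let $D=\dim E_r$ and take the unit vectors
$$\xi=D^{-1/2}\sum_je_j\otimes(0\oplus e_j),\qquad\eta=D^{-1/2}\sum_je_j\otimes(e_j\oplus0).$$
Then $\langle P(T)\xi,\eta\rangle=\lambda D^{-1}\sum_{i,j}\Gamma_{P_{ij}}(e_j,e_i)$. Average this over the signs. Since $\tau(A_{\ell,\mathbf q}^2)=\mu^4$, the average is $\lambda\sum_\ell I_\ell$, where
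$$I_\ell=\sum_{\mathbf q}\mathbb E\Big[\prod_s\phi_{s,q_s}\big(\zeta_{a_s+L_s}^{2^{a_s}}\big)\ \bar\zeta_k^{\,2^k}\,\partial_k\Phi_{\ell,\mathbf q}\Big].$$

Expand in Fourier series. The general term is
$$\prod_s\overline{\hat\phi_{s,q_s}(n_s')}\hat\phi_{s,q_s}(n_s)\cdot xe^{-x}\cdot\mathbb E\exp\Big(i\sum_s2^{a_s}(n_s\theta_k-n_s'\theta_{a_s+L_s})\Big),$$
where $x=1+2^{-k}\sum_sn_s2^{a_s}\in[\frac12,\frac32]$.

Integration in $\theta_0$ removes the term unless $\sum_s(n_s-n_s')2^{a_s}=0$. Since $|n_s-n_s'|<2^{L_s}$, this forces $n_s=n_s'$, successively for $s=r,\dots,1$. In the surviving terms, the sum in the exponent is a symmetric Cauchy variable of scale at most $\sum_s|n_s|2^{-L_s}\le\frac12$. The expectation is therefore at least $e^{-1/2}$. By (5) and (1),
$$I_\ell\ge\gamma\prod_s\sum_q\|\phi_{s,q}\|_2^2\ge\gamma/2.$$
Consequently some choice of signs gives
$$|\langle P(T)\xi,\eta\rangle|\ge\gamma\kappa^{2r+1}\mu.\tag{9}$$

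### 2.6 Passing to finite dimension

The degree of $P$ is at most $N=2^{m_r+1}$. Let $S$ be the nilpotent shift on $\mathbb C^{N'}$, where $N'=N^2+N$, and let $e$ be the normalized all-ones vector.

The operator $T'=T\otimes S$ has polynomial bound $c$. Indeed, $p(T')$ is a compression of $p(T\otimes U)$, where $U$ is the bilateral shift, and the latter has norm $\sup_{|\zeta|=1}\|p(\zeta T)\|$.

Put $\tilde P=\sum_k(1-k/N')^{-1}\hat P(k)z^k$. Then $\|\tilde P\|_\infty\le2\|P\|_\infty$. Since $\langle S^ke,e\rangle=1-k/N'$,
$$\langle\tilde P(T')(\xi\otimes e),\eta\otimes e\rangle=\langle P(T)\xi,\eta\rangle.$$

Restrict $T'$ to the invariant subspace generated by the $D$ components of $\xi\otimes e$. By (4), its dimension is at most $DN'\le2^{C_1\mu}$ for an absolute $C_1\ge1$. Add a zero block if necessary. Paulsen's theorem and (9) give
$$\sigma(n,c)\ge\gamma\kappa^{2r+1}\mu\qquad\text{whenever }n\ge2^{C_1\mu}.$$

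For large $n$, choose the largest starting integer $M_r$ for which $C_1\mu\le\log_2n$. Increasing it by one increases each term of its sequence by at most one and introduces at most one new factor, equal to $M_*$. This multiplies $\mu$ by at most $2M_*$. Hence $\mu\ge\gamma\log n$.

Also $M_r\le\log_2n$, so $r\le\log^*n-1$. This proves the lower bound in Theorem 1 for large $n$. For bounded $n$ it follows from $\sigma(n,c)\ge1$. ∎

## 3. Proof of Theorem 2

Fix $T$ with $\sup_{k\ge0}\|T^k\|\le c$, and write $\|F\|_T=\|F(T)\|$. The *spectrum* of a function means its set of Fourier frequencies. Integrals on the circle are normalized.

### 3.1 Frequency blocks

We begin with Peller's estimate. If a possibly rectangular matrix polynomial $F$ has spectrum in $[A,A']$, for integers $1\le A\le A'$, then
$$\|F\|_T\le c^2\sqrt{A'/A}\,\|F\|_\infty.\tag{10}$$
Indeed, put $a=(A+1)^{-1}\sum_0^Az^j$ and $b=\sum_0^{A'}z^j$. The coefficients of $ab$ equal $1$ on $[A,A']$, so
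$$F(T)=\int F(\zeta)\otimes a(\bar\zeta T)b(\bar\zeta T)\,d\zeta.$$
Cauchy–Schwarz and Parseval bound this by $c^2\|a\|_2\|b\|_2\|F\|_\infty$.

Choose a smooth $0\le v\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define kernels by $\hat V_l(n)=v(2^{-l}n)$ and $W_l=V_l-V_{l-1}$. They satisfy $\|V_l\|_1\le C$ and $\int|W_l(\zeta)||1-\zeta|\,d\zeta\le C2^{-l}$.

For a square matrix polynomial $P$ with $\|P\|_\infty\le1$, put $P_l=W_l*P$ for $l\ge1$. Its spectrum lies in $[2^{l-1},2^{l+1}]$. Every sum of consecutive $P_l$ has supremum norm at most $C$. By (10),
$$\|P_lG\|_T\le4c^2\|P_lG\|_\infty\quad\text{if }\operatorname{spec}G\subset[-2^{k+2},2^{k+2}]\text{ and }l\ge k+4.\tag{11}$$

Let $\delta(R)$ be the least constant such that
$$\|P\|_T\le\delta(R)\,m\,\|P\|_\infty$$
whenever $\operatorname{spec}P\subset[2^a,2^{a+m}]$, for integers $a\ge0$ and $m\ge R$. The function $\delta$ is nonincreasing. For such $P$,
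$$P=V_a*P+\sum_{l=a+1}^{a+m}P_l,$$
so (10) gives $\delta(1)\le Cc^2$. We shall prove that $\delta$ decays.

### 3.2 Matrix cutoffs

Let $d_k$ be $(\sum_{0\le n<2^k}z^n)^2$ normalized in $L^2$, and let $K_k=|d_k|^2$. This Jackson kernel has mass $1$ and spectrum in $[-2^{k+1},2^{k+1}]$. Direct computation gives
$$\|d_k\|_1\le2\cdot2^{-k/2},\qquad\int K_k(\zeta)|1-\zeta|^2d\zeta\le3\cdot4^{-k}.$$

Fix $P$ with $\|P\|_\infty\le1$. For $k\ge1$ and $b\ge0$, define
$$S_k^b=\sum_{t=1}^b4^t\,K_k*(P_{k+t}^*P_{k+t}),\qquad e_k^b=K_k*(I+S_k^b)^{-1}.$$
Then $I=e_k^0\ge e_k^1\ge\dots\ge0$ pointwise, and $\operatorname{spec}e_k^b\subset[-2^{k+1},2^{k+1}]$.

**Lemma 6.**

(a) $\|P_{k+t}e_k^b\|_\infty\le4\cdot2^{-t/2}$ for $1\le t\le b$.

(b) Let $b\ge1$, $w=2^{8b}$ and $k>w$. Put $F_i=I-e_i^b$ and $G_k=w^{-1}\sum_{k-w<i\le k}F_i$. There is a polynomial $A_k$ with spectrum in $[2^{k-w},2^{k+2}]$ such that $\|G_k-A_k\|_\infty\le C2^{-b}$.

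*Proof.* (a) Fix a unit vector $x$ and put $y(\zeta)=(I+S_k^b(\zeta))^{-1}x$. Then $\langle S_k^b(\zeta)y(\zeta),y(\zeta)\rangle\le1$. So the polynomial
$$z\mapsto d_k(z\bar\zeta)P_{k+t}(z)y(\zeta)$$
has $L^2$ norm at most $2^{-t}$. Its degree is less than $2^{k+t+2}$, so its supremum norm is at most $2\cdot2^{(k-t)/2}$. Multiply by $|d_k(z\bar\zeta)|$ and integrate in $\zeta$ to obtain (a).

(b) We first prove a paraproduct estimate. If a vector function $g$ has spectrum in $[-2^{q+1},2^{q+1}]$, where $q\ge1$, then
$$\sum_{i\ge q}\|F_ig\|_2^2\le C4^b\|g\|_2^2.\tag{12}$$
The rotation $g_\zeta(z)=g(\zeta z)$ satisfies $\|g_\zeta-g\|_2\le2^{q+1}|1-\zeta|\|g\|_2$. Therefore
$$\|P_lg-W_l*(Pg)\|_2\le C2^{q-l}\|g\|_2,$$
and Parseval gives $\sum_{l\ge q}\|P_lg\|_2^2\le C\|g\|_2^2$. Since $F_i^2\le F_i\le K_i*S_i^b$,
$$\|F_ig\|_2^2\le\sum_{t=1}^b4^t\int(K_i*K_i)(\zeta)\|P_{i+t}g_\zeta\|_2^2\,d\zeta\le\sum_{t=1}^b4^t\big(2\|P_{i+t}g\|_2^2+C4^{q-i}\|g\|_2^2\big).$$
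Summing over $i\ge q$ proves (12).

By Nehari–Page, the distance from $G_k$ to $z^{2^{k-w}}H^\infty$ is $\sup\|\mathbb P_-(G_kf)\|_2$, over vector functions $f$ with $\|f\|_2=1$ and spectrum in $[-2^{k-w},\infty)$. Let $f^{(i)}$ be the part of $f$ with frequencies at most $2^{i+1}$. Then $\mathbb P_-(F_if)=\mathbb P_-(F_if^{(i)})$.

Split $(k-w,k]$ into $\sqrt w$ blocks of length $\sqrt w$, and let $q(i)$ be the first index in the block of $i$. Orthogonality gives $\sum_i\|f^{(i)}-f^{(q(i))}\|_2^2\le\sqrt w$. Applying (12) once in each block, we obtain
$$\sum_i\|F_if^{(i)}\|_2^2\le C4^b\sqrt w .$$
By Cauchy–Schwarz, the distance is at most $C2^bw^{-1/4}=C2^{-b}$. Convolve an approximant with $V_{k+1}$, which fixes $G_k$. The result is the required $A_k$. ∎

### 3.3 A recursion

**Lemma 7.** Let $R\ge5$ and $r\ge1$ be integers. Set $b_0=0$, $b_1=2^R$, and $b_{j+1}=2^{2^{17b_j}}$ for $j\ge1$. Then, for an absolute constant $C_0$,
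$$\delta(b_r^2)\le C_0c^2r^{-1/2}\delta(R)+C_0c^42^{-R/2}.$$

*Proof.* Suppose $\|P\|_\infty\le1$ and $\operatorname{spec}P\subset[2^a,2^{a+m}]$, with $m\ge b_r^2$. Let $L=\{a+1,\dots,a+m\}$. For $1\le j\le r$, define
$$H_j=\sum_{t=R}^{b_j}\frac1t\ge1,\qquad h_j(t)=\frac{1_{[R,b_j]}(t)}{H_jt},\qquad Q_{j,k}=\sum_th_j(t)P_{k+t}.$$
Each $h_j$ is a probability distribution. Counting the boundary blocks gives
$$\Big\|P-\frac1r\sum_{k\in L}\sum_{j=1}^rQ_{j,k}\Big\|_T\le Cc^2b_r\le Cc^2m2^{-R}.\tag{13}$$
With $\Delta_{j,k}=e_k^{b_{j-1}}-e_k^{b_j}$, split
$$Q_{j,k}=Q_{j,k}e_k^{b_j}+Q_{j,k}\Delta_{j,k}+Q_{j,k}(I-e_k^{b_{j-1}}).$$

**First term.** Lemma 6(a) and (11) give
$$\|Q_{j,k}e_k^{b_j}\|_T\le Cc^22^{-R/2}.\tag{14}$$

**Second term.** Write $\sum_jQ_{j,k}\Delta_{j,k}$ as the row $(z^{-2^{k+2}}Q_{j,k})_j$ times the column $(z^{2^{k+2}}\Delta_{j,k})_j$.

The column has spectrum in $[2^{k+1},2^{k+3}]$, and $\sum_j\Delta_{j,k}^2\le\sum_j\Delta_{j,k}\le I$. By (10), its $T$-norm is at most $2c^2$.

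For $s\ge R$, the polynomial $z^{-2^{k+2}}\sum_{t=R}^sP_{k+t}$ has spectrum in $[2^{k+1},2^{k+s+1}]$. Its $T$-norm is therefore at most $Cs\delta(R)$. Since $\sum_{s\ge R}s(h_j(s)-h_j(s+1))\le2$, summation by parts bounds the $T$-norm of each entry of the row by $C\delta(R)$. Thus
$$\Big\|\sum_jQ_{j,k}\Delta_{j,k}\Big\|_T\le Cc^2\sqrt r\,\delta(R).\tag{15}$$

**Third term.** It vanishes for $j=1$. Fix $j\ge2$, put $b=b_{j-1}$, and use the notation of Lemma 6(b). Drop the index $j$ from $H,h,Q$. The choice of $b_j$ gives $H\ge w^2$ and $m\ge w^2$. We claim that
$$\Big\|\sum_{k\in L}Q_kF_k\Big\|_T\le Cc^4m2^{-b}.\tag{16}$$

Let $L'=L+w$. Then
$$\sum_{k\in L'}Q_kG_k=\frac1w\sum_{i=0}^{w-1}\ \sum_{k\in L+w-i}Q_{k+i}F_k .$$
Since $\|h(\cdot-i)-h\|_{\ell^1}\le2w/H$, estimate (11) shows that this differs from $\sum_{k\in L}Q_kF_k$ by at most $Cc^2(w+mw/H)\le Cc^2m/w$ in $T$-norm. Replacing $G_k$ by $A_k$ costs at most $Cc^2m2^{-b}$, again by (11). It remains to bound $\sum_{k\in L'}Q_kA_k$.

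Let $\tilde h(t)=h(t)-h(-t)$. The partial sums of $\sum\sin(t\theta)/t$ are uniformly bounded. Hence the truncated Hilbert matrix $(\tilde h(l-k))_{l,k}$ has norm at most $C/H$.

Let $L''$ be the integer interval $[\min L',\max L'+b_j]$, so $|L''|\le2m$. We have $\|P_l\|_T\le Cc^2$, and $\|A_k\|_T\le Cc^2w$ because $\delta(1)\le Cc^2$. Multiplying a row, the Hilbert matrix and a column gives
$$\Big\|\sum_{l\in L'',\,k\in L'}\tilde h(l-k)P_lA_k\Big\|_T\le Cc^4mw/H.$$
The sum on the left equals $\sum_{k\in L'}(Q_k-Q_k^-)A_k$, where
$$Q_k^-=\sum_{t:\,k-t\in L''}h(t)P_{k-t}.$$
Summation by parts gives $\|Q_k^-\|_\infty\le C/H$. The product $Q_k^-A_k$ has spectrum in $[2^{k-w},2^{k+3}]$, so $\|Q_k^-A_k\|_T\le Cc^2w/H$. Hence $\|\sum_{k\in L'}Q_kA_k\|_T\le Cc^4m/w$. This proves (16).

Combine (13)–(16) and divide by $m$. ∎

### 3.4 Iteration

Take $r=\lceil16C_0^2c^4\rceil$ and $R_0=5+\lceil4\log_2c\rceil$. Let $R_{i+1}$ be the number $b_r^2$ that Lemma 7 associates with $R=R_i$. Then $R_i\ge R_0+2i$, so
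$$\delta(R_{i+1})\le\tfrac14\delta(R_i)+C_0c^22^{-i}.$$
By induction, $\delta(R_i)\le Cc^22^{-i}$.

Also $\log^*R_{i+1}\le\log^*R_i+3r$, so $\log^*R_{i+1}\le Cc^4(i+1)$. Given $m\ge R_0$, choose $i$ with $R_i\le m<R_{i+1}$. We obtain
$$\delta(m)\le Cc^2e^{-\gamma c^{-4}\log^*m}.$$
For $m<R_0$, this follows from $\delta(1)\le Cc^2$.

Finally, if $\deg P\le N$, then $P-P(0)$ has spectrum in $[1,2^m]$ with $m=\lceil\log_2N\rceil$, and $\log^*m\ge\log^*N-1$. The constant term is absorbed because $e^{\log^*N}\le C\log N$. Theorem 2 follows. ∎

## 4. From degree to dimension

We prove the upper bound in Theorem 1. Let $T$ be $n\times n$ with polynomial bound $c$, and let $P$ be a matrix polynomial with $\|P\|_\infty\le1$. Replacing $T$ by $\rho T$ and later letting $\rho\uparrow1$, we may assume that its eigenvalues satisfy $|\lambda_1|\le\dots\le|\lambda_n|<1$. Put
$$d_j=1-|\lambda_j|,\qquad\varphi_j(z)=\frac{z-\lambda_j}{1-\bar\lambda_jz},\qquad\Omega_j=\Big\{|\varphi_j|<1-\frac1{2n}\Big\},\qquad\Omega=\bigcup_j\Omega_j .$$

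**A crude estimate.** The product $\Theta=\prod_j\varphi_j$ satisfies $\Theta(T)=0$, and $|\Theta|\ge\frac12$ on $\partial\Omega$. Applying the polynomial bound to $\zeta\mapsto(\Theta(z)-\Theta(\zeta))/(z-\zeta)$ gives
$$\|(z-T)^{-1}\|\le\frac{8c}{1-|z|^2}\qquad(z\in\partial\Omega).$$
By conformal invariance, $\int_{\partial\Omega_j}|dz|/(1-|z|^2)\le4\pi n$. Cauchy's formula therefore gives, for every matrix function $F$ analytic in the disc,
$$\|F(T)\|\le16cn^2\sup_\Omega\|F\|.\tag{17}$$

**A partition of unity.** We use a product construction in the spirit of Jones's interpolation formula [J]. Put
$$\psi_j=n^4\Big(\frac{d_j}{1-\bar\lambda_jz}\Big)^{1/2},\qquad g_j=\frac1{1+\psi_j},\qquad F_j=(1-g_j)\prod_{i>j}g_i .$$
Since $|\arg\psi_j|\le\pi/4$, we have $|1-g_j|\le\sqrt2(1-|g_j|)$. Telescoping yields
$$\sum_j|F_j|\le\sqrt2,\qquad\sum_jF_j=1-\prod_jg_j .$$

Let $P^{(j)}$ be the Fejér mean of order $N=n^{61}$ of $P\circ\varphi_j^{-1}$. Then $\|P^{(j)}\|_\infty\le1$. Estimating Taylor coefficients gives
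$$\|P(z)-P^{(j)}(\varphi_j(z))\|\le N^{-1}(1-|\varphi_j(z)|)^{-2}.\tag{18}$$
Set $\tilde P=\sum_jF_j\cdot(P^{(j)}\circ\varphi_j)$. We claim that $\|P-\tilde P\|\le Cn^{-2}$ on $\Omega$.

Let $z\in\Omega_i$. The identity
$$1-|\varphi_i(z)|^2=\frac{(1-|\lambda_i|^2)(1-|z|^2)}{|1-\bar\lambda_iz|^2}$$
implies $|1-\bar\lambda_iz|\le8nd_i$ and $1-|z|\ge d_i/(8n)$. In particular, $|\prod_jg_j(z)|\le|g_i(z)|\le3n^{-3}$. For each $j$ there are three cases.

- If $j<i$, then $|F_j(z)|\le|g_i(z)|\le3n^{-3}$.
- If $j\ge i$ and $|1-\bar\lambda_jz|\ge n^{14}d_j$, then $|F_j(z)|\le|\psi_j(z)|\le n^{-3}$.
- Otherwise, $d_i\ge d_j$ gives $1-|\varphi_j(z)|^2\ge1/(8n^{29})$. The right side of (18) is then at most $256n^{-3}$.

The claim follows from
$$P-\tilde P=P\prod_jg_j+\sum_jF_j\,(P-P^{(j)}\circ\varphi_j).$$
By (17), $\|P(T)-\tilde P(T)\|\le Cc$.

**Conclusion.** Each $F_j$ is analytic and zero-free near the closed disc. So $F_j=a_j^2$ with $a_j$ in the disc algebra, and $\sum_j|a_j|^2\le\sqrt2$. Apply Bourgain's theorem to $a\mapsto a(T)x$, and to $a\mapsto a(T)^*x$ with values in the conjugate Hilbert space. This gives
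$$\Big\|\sum_ja_j(T)^*a_j(T)\Big\|\le Cc^2,\qquad\Big\|\sum_ja_j(T)a_j(T)^*\Big\|\le Cc^2 .$$
Since
$$\tilde P(T)=\sum_j(I\otimes a_j(T))\,P^{(j)}(\varphi_j(T))\,(I\otimes a_j(T)),$$
we obtain
$$\|P(T)\|\le Cc+Cc^2\max_j\|P^{(j)}(\varphi_j(T))\|.$$

Every power of $\varphi_j(T)$ has norm at most $c$. Theorem 2, with $N=n^{61}$, now gives
$$\|P(T)\|\le Cc^4e^{-\gamma c^{-4}\log^*n}\log n .$$
Paulsen's theorem completes the proof of Theorem 1. ∎
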